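\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Sph}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\loc}{\mathrm{loc}}

\newtheorem{thm}{THEOREM}[section]
\newtheorem{prop}[thm]{PROPOSITION}
\newtheorem{defn}[thm]{DEFINITION}
\newtheorem{remark}[thm]{REMARK}
\numberwithin{equation}{section}

\begin{document}
\title[A short proof of global controllability for wave maps]{A short proof of global controllability for the wave maps equation from a circle to a sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Coron, Krieger and Xiang \cite{CKX1} proved that wave maps from $\Sph^1$ to $\Sph^k$, $k\geq 2$, are globally exactly controllable by a force acting in any nonempty open set. We give a short, self-contained proof. The controlled trajectory is assembled directly from free wave maps, without damping, observability or local controllability. The construction works in every time larger than the length of the longest uncontrolled arc, whatever the energy, and this is sharp. It also applies to homotopic states in any compact target.
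\end{abstract}
\maketitle

\section{Introduction}

The control theory of wave maps began with the work of Krieger and Xiang \cite{KX}, who treated maps from a circle to a sphere with energy below $2\pi$. Coron, Krieger and Xiang removed the energy restriction in \cite{CKX1}, and reached general compact targets in \cite{CKX2}. This paper derives the global controllability theorem of \cite{CKX1} from three elementary facts:
\begin{itemize}
\item The free equation is unchanged when $t$ and $x$ are exchanged.
\item Two curves of finite length cannot cover $\Sph^k$ if $k\geq 2$.
\item If the parameter in a family of free wave maps is made to depend on $x$, the result is a controlled wave map, and the control vanishes wherever the parameter is locally constant.
\end{itemize}

We use the framework of \cite{KX,CKX1}. Let $\Sph^1=\R/2\pi\Z$, let $\Sph^k\subset\R^{k+1}$ be the unit sphere, and fix a nonempty open set $\omega\subset\Sph^1$. With $\Box=-\partial_t^2+\partial_x^2$, the controlled equation is
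\begin{equation}\label{eq:cwm}
\Box\phi=\left(|\phi_t|^2-|\phi_x|^2\right)\phi+f^{\phi^\perp},
\qquad f^{\phi^\perp}:=f-(f\cdot\phi)\phi,
\end{equation}
where the $\R^{k+1}$-valued control $f$ is supported in $[0,T]\times\omega$. A \emph{state} is a pair $(g,h)\in H^1\times L^2$ with $|g|=1$ and $g\cdot h=0$. We write $\mathbf H(M)$ for the set of states on $\Sph^1$ whose energy $\int(|g'|^2+|h|^2)$ is at most $M$. A \emph{solution} is a sphere-valued distributional solution for which $\phi[t]:=(\phi,\phi_t)(t,\cdot)$ is continuous in $H^1\times L^2$. It is determined by $\phi[0]$ and $f$; see Remark \ref{rem:unique}.

Theorem 1.9 of \cite{CKX1} says that, for $k\geq2$, any two states in $\mathbf H(M)$ are joined by a control in $C([0,T];L^2)$, in an effectively computable time $T$ depending on $M$. We address two questions about this result.

\medskip
{\bf (Q1)} Is there a direct proof? In \cite{CKX1}, damping and a quantitative propagation of smallness bring the solution near a harmonic map, and a power series expansion then pushes its energy below that of the harmonic map. This is repeated until the semi-global controllability theorem of \cite{KX} applies. The proof in \cite{CKX2} combines the damped dynamics with local controllability around closed geodesics, controllability between closed geodesics, and the return method.

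\medskip
{\bf (Q2)} Can the control time be independent of $M$, and what is its best value? Set
\[
T_0:=\text{the largest length of an arc contained in }\Sph^1\setminus\omega,
\]
with $T_0=0$ if there is no such arc. Thus $T_0<2\pi$. For the target $\Sph^1$ the equation is linear in the angle, and $T_0$ is the threshold \cite[Theorem 1.10]{CKX1}. For other targets the question is left open in \cite[(Q3)]{CKX1} and again in \cite[Section 1.1, item (iv)]{CKX2}.

\medskip
The following theorem and its proof answer both questions.

\begin{thm}[Global exact controllability for $\Sph^k$-target]\label{thm:main}
Let $k\geq2$, $M>0$ and $T>T_0$; for instance, $T=2\pi$. There is an effectively computable $C=C(k,M,T,\omega)$ with the following property. For all $u[0],u[T]\in\mathbf H(M)$ there is a control $f\in C([0,T];L^2(\Sph^1))$, compactly supported in $[0,T]\times\omega$, such that
\[
\sup_{0\leq t\leq T}\|f(t)\|_{L^2(\Sph^1)}\leq C
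\]
and the solution of \eqref{eq:cwm} with $\phi[0]=u[0]$ satisfies $\phi[T]=u[T]$.
\end{thm}

The only analytic input is the Cauchy theory of the free equation, whose proof we include. No result of \cite{KX,CKX1,CKX2} and no controllability result for linear equations is used. The obstruction to stabilization found in \cite{CKX1} is an independent statement, with a short proof by degree theory, and we do not revisit it.

The next theorem is a complement, and is not needed for Theorem \ref{thm:main}. For a submanifold $\cM\subset\R^m$, the controlled equation requires that $\phi$ take values in $\cM$ and that $\Box\phi-f$ be normal to $\cM$ at $\phi$.

\begin{thm}[Sharp time and general targets]\label{thm:sharp}
\leavevmode

(i) If $0<T\leq T_0$, no $L^2$ control supported in $[0,T]\times\omega$ joins two distinct constant states in time $T$.

(ii) Let $\cM\subset\R^m$ be a smooth compact submanifold without boundary, and let $T>T_0$. Any two states whose first components are homotopic loops in $\cM$ are joined in time $T$ by a control $f\in C([0,T];L^2(\Sph^1))$ compactly supported in $[0,T]\times\omega$.
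\end{thm}

Part (ii) gives \cite[Theorem 1.1]{CKX2} in the optimal time, and includes the case of the target $\Sph^1$.

Several ingredients of the proof are classical. Constructing controls by solving in the $x$ direction goes back to Cirin\`a \cite{Cirina} and was developed by Li and his collaborators \cite{Li,LiYu}. Step 1 in Section \ref{sec:strategy} is their construction for control at both ends of an interval. The exchange of $t$ and $x$ is used for estimates by Zuazua \cite{Zuazua} and, for wave maps, in \cite{KX}. For vector-valued hyperbolic systems, internal controls are obtained from boundary controls by cut-offs in \cite{ACO,HO}. Gluing manifold-valued solutions inside $\omega$ appears in \cite{CX,CKX2}, where it serves to connect closed geodesics. What we add is to glue \emph{along a path of free wave maps}, a form of variation of constants. This respects the target and gives a control in $C_tL^2_x$ for arbitrary data of finite energy.

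Section \ref{sec:pre} states the Cauchy theory, which is proved in Appendix \ref{sec:app}. Theorem \ref{thm:main} is proved in Section \ref{sec:control}, and Theorem \ref{thm:sharp} in Section \ref{sec:sharp}.

\section{Preliminary results on free wave maps}\label{sec:pre}

We work on the plane and regard functions on $\Sph^1$ as periodic functions on $\R$. Put $\cH(I):=H^1\times L^2(I;\R^{k+1})$ for a compact interval $I$. A state on $\R$ is only required to lie in $\cH_\loc:=H^1_\loc\times L^2_\loc$. Let
\[
\cX:=\{\psi\in H^1_\loc(\R^2;\R^{k+1}):\ \Box\psi\in L^2_\loc\},
\]
with the seminorms $\|\psi\|_{\cX(Q)}:=\|\psi\|_{H^1(Q)}+\|\Box\psi\|_{L^2(Q)}$ for bounded $Q$. We use the Cauchy data on both families of lines:
\[
\psi[t]:=(\psi,\psi_t)(t,\cdot),\qquad \psi\langle x\rangle:=(\psi,\psi_x)(\cdot,x).
\]

Write $\partial_\pm:=\partial_t\pm\partial_x$. Since $\partial_\mp\partial_\pm\psi=-\Box\psi$, the maps $t\mapsto\partial_\pm\psi(t,\cdot\mp t)$ belong to $H^1_\loc(\R;L^2_\loc)$ for every $\psi\in\cX$, and so does $t\mapsto\psi(t,\cdot)$. Hence $t\mapsto\psi[t]$ is continuous in $\cH_\loc$, and in particular $\psi$ is continuous. By symmetry $x\mapsto\psi\langle x\rangle$ is continuous in $\cH_\loc$ too, and
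\begin{equation}\label{eq:trace}
\sup_{|a|\leq R}\left(\|\psi[a]\|_{\cH([-R,R])}+\|\psi\langle a\rangle\|_{\cH([-R,R])}\right)\leq C_R\|\psi\|_{\cX((-3R,3R)^2)}.
\end{equation}

\begin{defn}
A free wave map is a sphere-valued $\psi\in\cX$ that solves \eqref{eq:cwm} on $\R^2$ with $f=0$.
\end{defn}

\begin{prop}[Well-posedness and smooth dependence]\label{prop:cauchy}
For every state $d$ on $\R$ and every $t_0\in\R$, there is a unique free wave map $\psi$ with $\psi[t_0]=d$. Moreover, let $I=[c-R,c+R]$ and $D=\{|t-t_0|+|x-c|\leq R\}$.

(i) The restriction of $\psi$ to $D$ depends only on the restriction of $d$ to $I$.

(ii) If $(d^s)_{s\in[0,1]}$ is a $C^2$ path of states in $\cH_\loc$, the solutions $\psi^s$ form a $C^2$ path in $\cX$. Its norm in $C^2([0,1];\cX(D))$ is effectively bounded in terms of $R$ and the norm of $(d^s)$ in $C^2([0,1];\cH(I))$.
\end{prop}

Exchanging $t$ and $x$ preserves $\cX$ and changes the sign of both sides of the free equation. So Proposition \ref{prop:cauchy} also applies to the \emph{sidewise} problem $\psi\langle x_0\rangle=d$. Applied to long intervals, part (i) then gives, for free wave maps $\psi$ and $\tilde\psi$,
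\begin{equation}\label{eq:wedge}
\begin{aligned}
\psi\langle x_0\rangle=\tilde\psi\langle x_0\rangle\text{ for }t<t_1
&\ \Longrightarrow\ \psi=\tilde\psi\text{ for }t\leq t_1-|x-x_0|,\\
\psi\langle x_0\rangle=\tilde\psi\langle x_0\rangle\text{ for }t>t_1
&\ \Longrightarrow\ \psi=\tilde\psi\text{ for }t\geq t_1+|x-x_0|.
\end{aligned}
\end{equation}

\section{Global controllability for $\Sph^k$-target, $k\geq2$}\label{sec:control}

\subsection{A three-step construction of the trajectory}\label{sec:strategy}

We cut the circle at finitely many points of $\omega$. On each arc we join the initial state to the final state by a free wave map. At each cut we deform the wave map on the left into the one on the right, through free wave maps. Finally, we run through this deformation as $x$ crosses a small neighbourhood of the cut. The last two steps use the following propositions.

\begin{prop}\label{prop:path}
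Let $k\geq2$, and let $d^0,d^1$ be states on $\R$ that coincide outside a compact interval $J$. They are joined by a $C^2$ path of states $(d^s)_{s\in[0,1]}$ in $\cH_\loc$ with $d^s=d^0$ outside $J$. Its norm in $C^2([0,1];\cH(J))$ is effectively bounded in terms of $k$, $|J|$ and the norms of $d^0,d^1$ in $\cH(J)$.
\end{prop}

\begin{prop}\label{prop:glue}
Let $(\psi^s)_{s\in[0,1]}$ be a $C^2$ path of free wave maps in $\cX$, and let $\chi\in C^\infty(\R;[0,1])$. Then $\phi(t,x):=\psi^{\chi(x)}(t,x)$ belongs to $\cX$ and solves \eqref{eq:cwm} with
\begin{equation}\label{eq:f}
f:=\left(2\chi'\,\partial_s\psi^s_x+\chi''\,\partial_s\psi^s+(\chi')^2\,\partial_s^2\psi^s\right)\big|_{s=\chi(x)}.
\end{equation}
Moreover $f\in C(\R;L^2_\loc)$, and for every compact interval $I$,
\begin{equation}\label{eq:fbound}
\|f(t)\|_{L^2(I)}\leq C_{\chi,I}\sup_{s}\left(\|\partial_s\psi^s(t)\|_{H^1(I)}+\|\partial_s^2\psi^s(t)\|_{H^1(I)}\right).
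\end{equation}
\end{prop}

We first deduce the main theorem, and then prove the two propositions.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose points $x_j$, $j\in\Z$, in the lift of $\omega$ to $\R$, such that
\[
0<x_{j+1}-x_j<T,\qquad x_{j+n}=x_j+2\pi\quad\text{for some }n\geq1.
\]
If $T>2\pi$, one point per period is enough. In general, lift a finite $\varepsilon$-dense subset of $\omega$, where $2\varepsilon<T-T_0$. Each interval $(x_j+\varepsilon,x_{j+1}-\varepsilon)$ then misses $\omega$, so $x_{j+1}-x_j\leq T_0+2\varepsilon<T$. Fix $\delta>0$ so small that, for all $j$,
\[
2\delta<x_{j+1}-x_j\leq T-6\delta,\qquad [x_j-\delta,x_j+\delta]\subset\omega,
\]
and put $c_j:=(x_j+x_{j+1})/2$.

Let $A$ and $B$ be the free wave maps with $A[0]=u[0]$ and $B[T]=u[T]$. By uniqueness they are $2\pi$-periodic in $x$. Below we make the same choices for the indices $j$ and $j+n$.

\medskip
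\noindent{\bf Step 1. Joining $A$ to $B$ on each arc.}
Let $\gamma_j:[T/2-\delta,T/2+\delta]\to\Sph^k$ be a shortest geodesic, at constant speed, from $A(T/2-\delta,c_j)$ to $B(T/2+\delta,c_j)$. Let $W_j$ be the free wave map with the sidewise data
\[
W_j\langle c_j\rangle(t)=
\begin{cases}
A\langle c_j\rangle(t), & t\leq T/2-\delta,\\
(\gamma_j(t),0), & |t-T/2|<\delta,\\
B\langle c_j\rangle(t), & t\geq T/2+\delta.
\end{cases}
\]
These data form a state, since the first component is continuous and the second need only be in $L^2_\loc$. On $[x_j,x_{j+1}]$ we have $|x-c_j|\leq T/2-3\delta$. Hence \eqref{eq:wedge} gives
\begin{equation}\label{eq:W}
\begin{aligned}
W_j&=A\ \text{ in a neighbourhood of }\ \{t<2\delta\}\times[x_j,x_{j+1}],\\
W_j&=B\ \text{ in a neighbourhood of }\ \{t>T-2\delta\}\times[x_j,x_{j+1}].
\end{aligned}
\end{equation}

\medskip
\noindent{\bf Step 2. Deforming $W_{j-1}$ into $W_j$.}
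By \eqref{eq:W}, the states $W_{j-1}\langle x_j\rangle$ and $W_j\langle x_j\rangle$ both equal $A\langle x_j\rangle$ for $t<2\delta$, and both equal $B\langle x_j\rangle$ for $t>T-2\delta$. Join them by the path $d_j^s$ of Proposition \ref{prop:path}, with $J:=[2\delta,T-2\delta]$. Let $\psi_j^s$ be the free wave map with $\psi_j^s\langle x_j\rangle=d_j^s$. By Proposition \ref{prop:cauchy}, this is a $C^2$ path in $\cX$ from $\psi_j^0=W_{j-1}$ to $\psi_j^1=W_j$. By \eqref{eq:wedge}, for all $s\in[0,1]$ and $|x-x_j|\leq\delta$,
\begin{equation}\label{eq:psi}
\psi_j^s=A\ \text{ for }t\leq\delta,\qquad \psi_j^s=B\ \text{ for }t\geq T-\delta.
\end{equation}

\medskip
\noindent{\bf Step 3. Gluing.}
Take $\chi\in C^\infty(\R;[0,1])$ equal to $0$ on $(-\infty,-\delta]$ and to $1$ on $[\delta,\infty)$. Define
\begin{equation}\label{eq:phi}
\phi(t,x):=\psi_j^{\chi(x-x_j)}(t,x)\qquad\text{for }c_{j-1}\leq x\leq c_j.
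\end{equation}
Then $\phi=W_j$ for $x_j+\delta\leq x\leq x_{j+1}-\delta$, so consecutive formulas agree near $x=c_j$. The map $\phi$ is $2\pi$-periodic in $x$. By Proposition \ref{prop:glue}, it solves \eqref{eq:cwm} with a control $f\in C(\R;L^2(\Sph^1))$ supported in the strips $|x-x_j|\leq\delta$, which lie over $\omega$.

Using \eqref{eq:psi} inside these strips and \eqref{eq:W} outside them, we get $\phi=A$ for $t\leq\delta$ and $\phi=B$ for $t\geq T-\delta$. In particular, $\phi[0]=u[0]$ and $\phi[T]=u[T]$.

To bound $f$, follow the construction. Proposition \ref{prop:cauchy} (ii), applied to constant paths, and \eqref{eq:trace} bound $A$, $B$ and their traces on every bounded set in terms of $M$. Since $|\gamma_j'|\leq\pi/(2\delta)$, they next bound $W_j$ and its traces. Proposition \ref{prop:path} bounds the path $d_j^s$, and Proposition \ref{prop:cauchy} (ii) bounds the path $\psi_j^s$. Finally, \eqref{eq:trace} and \eqref{eq:fbound} bound $f$. Each of these finitely many bounds is effective.
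\end{proof}

\subsection{Proof of Proposition \ref{prop:path}: interpolation in a stereographic chart}

\begin{proof}
Write $d^i=(g_i,h_i)$. The curves $g_0|_J$ and $g_1|_J$ have total length at most
\[
\Lambda:=|J|^{1/2}\left(\|g_0'\|_{L^2(J)}+\|g_1'\|_{L^2(J)}\right).
\]
For $0<r\leq1$, the $r$-neighbourhood of their images is covered by at most $\Lambda/r+2$ balls of radius $2r$. Its volume is therefore at most $C_k(\Lambda+2)r^{k-1}$. As $k\geq2$, this is less than the volume of $\Sph^k$ when $r=\varepsilon_k/(\Lambda+2)$, for a small constant $\varepsilon_k>0$. So some $p\in\Sph^k$ is at distance at least $r$ from both curves.

Let $P:\Sph^k\setminus\{p\}\to\R^k$ be the stereographic projection. On $J$ set
\begin{gather*}
y_s:=(1-s)P(g_0)+sP(g_1),\qquad w_s:=(1-s)\,DP(g_0)h_0+s\,DP(g_1)h_1,\\
d^s:=\left(P^{-1}(y_s),\ D(P^{-1})(y_s)\,w_s\right),
\end{gather*}
and set $d^s:=d^0$ outside $J$. Since $g_0=g_1$ at the endpoints of $J$, the first component of $d^s$ is continuous there. Thus $d^s$ is a state.

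The path $(y_s,w_s)$ is affine in $H^1\times L^2(J)$, and its norm is bounded in terms of $r$ and the data. Composition with the fixed smooth map $P^{-1}$ is smooth on $H^1(J)$, and $H^1(J)\subset L^\infty(J)$. Hence $s\mapsto d^s$ is smooth, and the chain rule gives the bound.
\end{proof}

\subsection{Proof of Proposition \ref{prop:glue}: variation of the parameter}

\begin{proof}
\noindent{\bf Step 1. The equation.}
The chain rule, which we justify in Step 2, gives
\begin{equation}\label{eq:chain}
\phi_t=\psi^s_t,\qquad \phi_x=\psi^s_x+\chi'\partial_s\psi^s,\qquad \Box\phi=\Box\psi^s+f,
\end{equation}
where the right-hand sides are evaluated at $s=\chi(x)$. Now $\Box\psi^s$ is a multiple of $\psi^s$, so the component of $\Box\phi$ orthogonal to $\phi$ is $f^{\phi^\perp}$. Applying $\Box$ to $|\phi|^2=1$ gives $\phi\cdot\Box\phi=|\phi_t|^2-|\phi_x|^2$. Together these are \eqref{eq:cwm}.

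\medskip
\noindent{\bf Step 2. Regularity.}
Let $Q$ be a bounded interval or rectangle. A path $F\in C^1([0,1];L^2(Q))$ has the representative $F^s=F^0+\int_0^s\partial_\sigma F^\sigma\,d\sigma$. At almost every point of $Q$ it is continuous in $s$, and
\begin{equation}\label{eq:sup}
\Big\|\sup_{s}|F^s|\Big\|_{L^2(Q)}\leq\|F^0\|_{L^2(Q)}+\int_0^1\|\partial_sF^s\|_{L^2(Q)}\,ds.
\end{equation}
So evaluation at $s=\chi(x)$ is a bounded operator from $C^1([0,1];L^2(Q))$ to $L^2(Q)$. This applies to every term in \eqref{eq:f} and \eqref{eq:chain} except $\partial_s^2\psi^s$. That term is continuous in $(s,t,x)$, and its supremum on compact sets is controlled by \eqref{eq:trace}.

Mollify $\psi^s$ in $(t,x)$. The mollified paths satisfy \eqref{eq:chain} classically, and they converge in $C^2([0,1];\cX)$. Hence every term converges in $L^2_\loc$, which proves \eqref{eq:chain} and $\phi\in\cX$. At almost every $(t,x)$, the vector $\Box\psi^s$ is a multiple of $\psi^s$ for all rational $s$, and so for all $s$ by continuity. This justifies taking $s=\chi(x)$ in Step 1.

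By the trace properties in Section \ref{sec:pre}, $\partial_s\psi^s(t)$ and $\partial_s^2\psi^s(t)$ are continuous functions of $(s,t)$ with values in $H^1(I)$. For the first term of \eqref{eq:f}, apply \eqref{eq:sup} with $Q=I$ and $F^s=\partial_s\psi_x^s(t)$. For the other two, use $H^1(I)\subset L^\infty(I)$. This gives \eqref{eq:fbound}. The same estimate for $\psi^s(t)-\psi^s(t')$ shows that $f$ is continuous in $t$ with values in $L^2(I)$.
\end{proof}

\begin{remark}
One might try instead to normalize $(1-\chi)W_{j-1}+\chi W_j$. This vector can vanish. Even where it does not, the resulting force contains products of first derivatives, which at a fixed time are a priori only in $L^1$. In \eqref{eq:f} no such products occur, because every $\psi^s$ solves the free equation.
\end{remark}

\section{Sharp control time and general targets}\label{sec:sharp}

\subsection{Proof of Theorem \ref{thm:sharp} (i): finite speed of propagation}

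\begin{proof}
Since $T\leq T_0$, some arc $[a,a+T]$ misses $\omega$. Suppose that a solution joins $(p,0)$ to $(q,0)$ in time $T$. The control vanishes on the two triangles with bases $\{0\}\times[a,a+T]$ and $\{T\}\times[a,a+T]$ and common apex $(T/2,a+T/2)$. By Remark \ref{rem:unique}, the solution equals $p$ on the first triangle and $q$ on the second. It is continuous at the apex, so $p=q$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sharp} (ii): keeping track of the homotopy class}

\begin{proof}
Let $\Pi$ be the nearest-point projection onto $\cM$, defined near $\cM$. We repeat the proof of Theorem \ref{thm:main} with three changes.

\medskip
\noindent{\bf (1) The Cauchy theory.}
The free equation is $\Box\psi=\Gamma(\psi)(\partial_+\psi,\partial_-\psi)$, where $\Gamma$ is, up to sign, the second fundamental form. Extend $\Gamma$ to a smooth, compactly supported field of symmetric bilinear maps on $\R^m$. Composition with $\Gamma$ is smooth on spaces of continuous functions. So the contraction argument of Appendix \ref{sec:app} applies, with constants depending on $\cM$.

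Only the proof that the fixed point takes values in $\cM$ must be changed. By Gu's theorem \cite{Gu}, smooth Cauchy data for a complete target give a global smooth wave map on $\R^{1+1}$. This map is the fixed point, by uniqueness. Smooth states are dense among states, by mollification and projection, and the fixed point depends continuously on the data. So it takes values in $\cM$ for every state. The rest of the appendix and Proposition \ref{prop:glue} use only that the nonlinearity is normal to the target.

\medskip
\noindent{\bf (2) The path of states.}
Proposition \ref{prop:path}, without the bound, holds whenever $g_0|_J$ and $g_1|_J$ are homotopic with fixed endpoints. Indeed, by sampling and approximating the homotopy we get a finite chain of $H^1$ curves from $g_0$ to $g_1$, with the same endpoints, in which consecutive curves $g,\tilde g$ are uniformly close. Join these by $\Pi((1-s)g+s\tilde g)$, and reparametrize so that the resulting path $g_s$ is stationary near the junctions. Then take
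\[
d^s:=\big(g_s,\ D\Pi(g_s)((1-s)h_0+sh_1)\big)\quad\text{on }J.
\]

\medskip
\noindent{\bf (3) The choice of $\gamma_j$.}
Since the two loops are homotopic, there is a continuous map $H:[0,T]\times\Sph^1\to\cM$ equal to $A$ for $t\leq T/2-\delta$ and to $B$ for $t\geq T/2+\delta$. In Step 1, let $\gamma_j$ be a smooth path homotopic, with fixed endpoints, to $H(\cdot,c_j)$ on $[T/2-\delta,T/2+\delta]$.

For $x\in[x_j,x_{j+1}]$, the paths $W_j(\cdot,x)|_J$ and $H(\cdot,x)|_J$ have the same endpoints, by \eqref{eq:W} and continuity. The loop they form depends continuously on $x$ and is contractible at $x=c_j$. It is therefore contractible for every such $x$. It follows that $W_{j-1}(\cdot,x_j)|_J$ and $W_j(\cdot,x_j)|_J$ are both homotopic to $H(\cdot,x_j)|_J$ with fixed endpoints. So (2) provides the path needed in Step 2, and \eqref{eq:phi} is the required trajectory.
\end{proof}

\appendix

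\section{Proof of Proposition \ref{prop:cauchy}}\label{sec:app}

The argument is standard; compare \cite{KT,Zhou,BJR}. It combines the one-dimensional null form estimate with Pohlmeyer's conservation law \cite{Pohlmeyer}.

\begin{proof}[Proof of Proposition \ref{prop:cauchy}]
Take $t_0=0$, write $I=[a,b]$, and give $\cH(I)$ the equivalent norm $\|(g,h)\|_I:=\|g\|_{L^\infty}+\|g'\|_{L^2}+\|h\|_{L^2}$. For $0<\tau\leq1$ let
\[
K:=\{(t,x):\ 0\leq t\leq\tau,\ a+t\leq x\leq b-t\}.
\]
Let $Y$ be the Banach space of solutions on $K$ of the linear wave equation with data in $\cH(I)$ and source in $L^2(K)$, with the norm
\[
\|\psi\|_Y:=\|\psi[0]\|_I+\sqrt\tau\,\|\Box\psi\|_{L^2(K)}.
\]

\noindent{\bf Step 1. Local solutions.}
For $\psi\in Y$, integration along characteristics gives
\begin{equation}\label{eq:m}
|\partial_\pm\psi(t,x)|\leq m_\pm(x\pm t),\qquad \|m_\pm\|_{L^2(I)}\leq\|\psi\|_Y,
\end{equation}
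where $m_\pm(y):=|\partial_\pm\psi(0,y)|+\int_0^\tau|\mathbf 1_K\Box\psi|(r,y\mp r)\,dr$. Integrating $\psi_t$ in time, and changing variables to $x\pm t$, we obtain respectively
\begin{equation}\label{eq:null}
\|\psi\|_{L^\infty(K)}\leq2\|\psi\|_Y,\qquad
\big\||\partial_+\psi_1|\,|\partial_-\psi_2|\big\|_{L^2(K)}\leq\|\psi_1\|_Y\|\psi_2\|_Y.
\end{equation}

The free equation is $\Box\psi=(\partial_+\psi\cdot\partial_-\psi)\psi$. With data $d$, it reads
\begin{equation}\label{eq:fix}
\psi=Ld+N(\psi,\psi,\psi).
\end{equation}
Here $Ld$ is the linear wave with data $d$, and $N(\psi_1,\psi_2,\psi_3)$ has zero data and source $(\partial_+\psi_1\cdot\partial_-\psi_2)\psi_3$. By \eqref{eq:null}, the trilinear map $N$ has norm at most $2\sqrt\tau$ on $Y$.

Let $\rho\geq1$ and $\sqrt\tau=1/(48\rho^2)$. For any $d\in\cH(I)$ with $\|d\|_I\leq\rho$, the right-hand side of \eqref{eq:fix} maps the ball $\|\psi\|_Y\leq2\rho$ into itself, and its derivative there has norm at most $1/2$. So it has a unique fixed point in this ball, which is smooth in $d$ by the implicit function theorem. Differentiating \eqref{eq:fix} along a path of data gives
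\begin{equation}\label{eq:ds}
\|\partial_s\psi^s\|_Y\leq2\|\partial_sd^s\|_I,\qquad
\|\partial_s^2\psi^s\|_Y\leq2\|\partial_s^2d^s\|_I+\|\partial_s\psi^s\|_Y^2.
\end{equation}
Uniqueness holds in all of $Y$: enlarge $\rho$ and apply the contraction estimate on successive thinner trapezoids.

\medskip
\noindent{\bf Step 2. The constraint.}
Suppose that $d$ is a state. Then $z:=|\psi|^2-1$ has zero Cauchy data and satisfies $\Box z=2(\partial_+\psi\cdot\partial_-\psi)z$. A backward characteristic triangle in $K$ has area at most $\tau^2$. So d'Alembert's formula and \eqref{eq:null} give $\|z\|_{L^\infty}\leq4\rho^2\tau\|z\|_{L^\infty}$, whence $z=0$.

\medskip
\noindent{\bf Step 3. Iteration.}
Now $\partial_\pm\psi$ is orthogonal to $\psi$, while $\partial_\mp\partial_\pm\psi$ is a multiple of $\psi$. Therefore $\partial_\mp|\partial_\pm\psi|^2=0$, and the energy on the top side of $K$ is at most the energy $E$ of $d$ on $I$. We can thus restart from the top side, keeping $\rho=1+\sqrt{2E}$ and the same $\tau$.

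After at most $\lceil R/\tau\rceil$ steps in each time direction, the solution is defined on $D$. The Cauchy data match at the interfaces, so $\Box\psi\in L^2(D)$. The solution is unique on $D$, which gives (i), and exhausting $\R^2$ by such sets gives the global solution. By \eqref{eq:m} and \eqref{eq:null}, the trace from $Y$ to the top side of $K$ has norm at most $4$. Iterating \eqref{eq:ds} therefore gives (ii).
\end{proof}

\begin{remark}[Uniqueness for the controlled equation]\label{rem:unique}
Let $\phi$ be any solution of \eqref{eq:cwm} with $f\in L^2_{t,x}$. Since $\Box\phi\in L^1_{t,x}$, the function $\partial_\pm\phi$ is absolutely continuous along almost every line in the direction $\partial_\mp$. The orthogonality used in Step 3 gives $\big|\partial_\mp|\partial_\pm\phi|\big|\leq|f|$. Hence $|\partial_\pm\phi|$ is bounded on $K$ by an $L^2$ function of $x\pm t$. It follows that $\Box\phi\in L^2(K)$, that is, $\phi\in Y$.

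On sphere-valued maps, the term $f^{\phi^\perp}$ adds at most $4\sqrt\tau\|f\|_{L^2(K)}$ to the Lipschitz constant in Step 1. Taking $\tau$ small and iterating, we conclude that on each characteristic triangle $\phi$ is determined by its data on the base and by the values of $f$ in the triangle.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ACO}
F. Alabau-Boussouira, J.-M. Coron and G. Olive,
\emph{Internal controllability of first order quasilinear hyperbolic systems with a reduced number of controls},
SIAM J. Control Optim. 55 (2017), 300--323.

\bibitem{BJR}
Z. Brze\'zniak, J. Jendrej and N. Rana,
\emph{Wave maps in dimension $1+1$ with an external forcing},
arXiv:2404.09195.

\bibitem{Cirina}
M. Cirin\`a,
\emph{Boundary controllability of nonlinear hyperbolic systems},
SIAM J. Control 7 (1969), 198--212.

\bibitem{CKX1}
J.-M. Coron, J. Krieger and S. Xiang,
\emph{Global controllability and stabilization of the wave maps equation from a circle to a sphere},
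arXiv:2307.08329.

\bibitem{CKX2}
J.-M. Coron, J. Krieger and S. Xiang,
\emph{Wave maps from circle to Riemannian manifold: global controllability is equivalent to homotopy},
arXiv:2509.12779.

\bibitem{CX}
J.-M. Coron and S. Xiang,
\emph{Global controllability to harmonic maps of the heat flow from a circle to a sphere},
arXiv:2402.08990.

\bibitem{Gu}
C.-H. Gu,
\emph{On the Cauchy problem for harmonic maps defined on two-dimensional Minkowski space},
Comm. Pure Appl. Math. 33 (1980), 727--737.

\bibitem{HO}
L. Hu and G. Olive,
\emph{The minimal control time for the exact controllability by internal controls of 1D linear hyperbolic balance laws},
arXiv:2403.20113.

\bibitem{KT}
M. Keel and T. Tao,
\emph{Local and global well-posedness of wave maps on $\R^{1+1}$ for rough data},
Internat. Math. Res. Notices (1998), no. 21, 1117--1156; arXiv:math/9807171.

\bibitem{KX}
J. Krieger and S. Xiang,
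\emph{Semi-global controllability of a geometric wave equation},
arXiv:2205.00915.

\bibitem{Li}
T. Li,
\emph{Controllability and Observability for Quasilinear Hyperbolic Systems},
AIMS Series on Applied Mathematics 3, 2010.

\bibitem{LiYu}
T. Li and L. Yu,
\emph{Exact boundary controllability for 1-D quasilinear wave equations},
SIAM J. Control Optim. 45 (2006), 1074--1083.

\bibitem{Pohlmeyer}
K. Pohlmeyer,
\emph{Integrable Hamiltonian systems and interactions through quadratic constraints},
Comm. Math. Phys. 46 (1976), 207--221.

\bibitem{Zhou}
Y. Zhou,
\emph{Uniqueness of weak solutions of $1+1$ dimensional wave maps},
Math. Z. 232 (1999), 707--719.

\bibitem{Zuazua}
E. Zuazua,
\emph{Exact controllability for semilinear wave equations in one space dimension},
Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 10 (1993), 109--129.

\end{thebibliography}

\end{document}
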